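\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\uu}{\mathfrak u}
\newcommand{\mm}{\mathfrak m}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}

\title[The KPZ fixed point from long-range zero-range processes]{The KPZ fixed point from zero-range processes with long jumps}
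\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equilibrium density fluctuations, over times of order $n$, of zero-range processes on $\Z$ with symmetric jump rates of order $|x|^{-1-\alpha}$, $3/2<\alpha<2$, and an asymmetry of size $n^{-\gamma}$. At $\gamma=1-3/(2\alpha)$, and under a spectral gap hypothesis, the limit is known to be a fractional stochastic Burgers equation.

We treat stronger asymmetries. If the flux has nonzero curvature and $\max\{0,\frac{3\alpha-5}{3\alpha-1}\}<\gamma<1-\frac{3}{2\alpha}$, then the finite-dimensional distributions of the field, in the spatial scale $n^{2(1-\gamma)/3}$, converge to those of the stationary KPZ fixed point. For $\alpha\le 5/3$ this determines the limit for every vanishing power of the asymmetry. The zero-range rate is an arbitrary Lipschitz function. No spectral gap, attractiveness or integrability is assumed.
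\end{abstract}

\maketitle

\section{Introduction}

This paper concerns zero-range processes on $\Z$ whose jump law has a symmetric part of order $|x|^{-1-\alpha}$ and an asymmetric part of size $\beta_n$, observed in equilibrium at times of order $n$. We ask for the limit of the density field when the asymmetry is stronger than the one which produces a fractional Burgers equation. We first describe two lines of work behind this question.

\subsection{Fractional Burgers limits}
Put $\gamma_c=1-3/(2\alpha)$. For $3/2\le\alpha<2$ and $\beta_n=\beta n^{-\gamma_c}$, Sethuraman \cite{S} proved that the field in the spatial scale $n^{1/\alpha}$, seen from the characteristic frame, is tight. Its limit points are energy solutions of an equation of the form
\begin{equation}\label{fsbe}
\partial_t\uu=-\zeta(-\Delta)^{\alpha/2}\uu-b\,\partial_x\uu^2+\sqrt{2\zeta}\,(-\Delta)^{\alpha/4}\dot{\mathcal W}.
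\end{equation}
Weaker asymmetries give $b=0$. The proof uses the second-order Boltzmann--Gibbs principle of \cite{GJ14,GJS}, and assumes a spectral gap bound. Related limits were found for exclusion processes \cite{GJ18} and for several species \cite{Z,CCGO}. Uniqueness of energy solutions of \eqref{fsbe} is now known \cite{GP20,GPP,CCGO}.

When $\alpha>3/2$ and $\beta_n\gg n^{-\gamma_c}$, the coefficient $b$ diverges in this scale, and these results give no limit. The discussion in \cite{S}, and the conjectures of \cite{BGS}, suggest that the system is then in the standard KPZ class.

\subsection{The KPZ fixed point}
The universal process of that class was constructed from TASEP in \cite{MQR}. It is also the limit of ASEP and the stochastic six-vertex model \cite{ACH}, and of the KPZ equation \cite{V,Wu}. Quastel and Sarkar \cite{QS} proposed reaching other models by varying the symmetric part of the generator while keeping the invariant measure fixed. Recently Gr\"afner, Gubinelli and Perkowski \cite{GGP} compared stochastic Burgers equations with different viscosities in this way, using a correlation inequality for polymer measures. They also noted that the polymer representation of the derivative formally survives when the Laplacian is replaced by a L\'evy generator.

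A general zero-range process is outside these frameworks. Its invariant measure is not that of a solvable model, and with long jumps its height function has no evident comparison principle, even when the rate is increasing.

\subsection{Sketch of main results}
Let $3/2<\alpha<2$ and
$$\gamma_*=\frac{(3\alpha-5)_+}{3\alpha-1}.$$
Then $\gamma_*<\gamma_c$, and $\gamma_*=0$ for $\alpha\le5/3$. Theorem \ref{main} identifies the limit whenever $\beta_n\ll n^{-\gamma_*}$. It is Gaussian for $\beta_n\ll n^{-\gamma_c}$, it is \eqref{fsbe} for $\beta_n\asymp n^{-\gamma_c}$, and it is the KPZ fixed point for $\beta_n\gg n^{-\gamma_c}$. The third regime is the main result. In the first two, what is new is that no spectral gap is needed. We do not obtain convergence at fixed asymmetry; Remark \ref{limits} lists what remains open.

The main step is a comparison of the zero-range semigroup with that of \eqref{fsbe}, which holds for times far beyond the Burgers scale (Corollary \ref{semigroups}). It takes the place of the Boltzmann--Gibbs principle. We map Fock space into $L^2$ of the invariant measure by sending exponential vectors to local equilibrium densities, and we restrict to states whose momenta satisfy $\sum_i|k_i|^{1/3}\le M$. The action of the generator on local equilibria is the computation familiar from Yau's relative entropy method \cite{Y}. The Fock space bounds are in the tradition of the graded sector condition \cite{SVY,GP20}. At frequency $k$, the error from the restriction and the error from the quartic terms both have relative size $\beta_n|k|^{5/3-\alpha}$. This is the origin of $\gamma_*$.

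It then remains to let $\zeta\downarrow0$ in \eqref{fsbe}. Here we follow the idea of comparing viscosities from \cite{QS,GGP}, but use only positivity of the derivative of the flow.

Section \ref{results} defines the model and states the theorem. Section \ref{proofs} contains the proofs.

\section{Models and Results}\label{results}

\subsection{Notation and Assumptions}
Fix $3/2<\alpha<2$. Let $s(x)=c_\alpha|x|^{-1-\alpha}1(x\ne0)$ be a probability on $\Z$, and define $c_*>0$ by
$$\sum_x s(x)(1-\cos kx)\sim c_*|k|^\alpha\qquad(k\to0).$$
Let $\mathfrak a$ be an odd function with $|\mathfrak a|\le Cs$, and put $\mm=\sum_x x\,\mathfrak a(x)$. In \cite{S}, $\mathfrak a(\pm1)=\pm1$ and $\mathfrak a$ vanishes elsewhere. The jump law is $p=s+\beta_n\mathfrak a$, where $\beta_n\ge0$ tends to zero. The process $\eta_t$ has generator
$$Lf(\eta)=\sum_{x,y}p(y-x)\,g(\eta(x))\{f(\eta^{x,y})-f(\eta)\},$$
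where $\eta^{x,y}$ is obtained by moving a particle from $x$ to $y$. We assume only that $g(0)=0$, that $g(k)>0$ for $k\ge1$, and
\begin{itemize}
\item[(LIP)] $\sup_k|g(k+1)-g(k)|<\infty$.
\end{itemize}

Fix a fugacity $0<\theta<\liminf_k g(k)$. Let $\nu_\rho$ be the product measure with marginal $\nu(k)\propto\theta^k/(g(1)\cdots g(k))$, whose mean and variance are $\rho$ and $\sigma^2$. The fugacity, as a function of the density, is denoted by $\tilde g$. It is analytic near $\rho$, and $\tilde g'(\rho)=\theta/\sigma^2$. The measure $\nu_\rho$ is invariant, and bounded local functions form a core for $L$ and its adjoint $L^*$ in $L^2(\nu_\rho)$ \cite{An,S01}. The process always starts from $\nu_\rho$. Set
$$\zeta_0=c_*\tilde g'(\rho),\qquad b_0=\tfrac12\mm\sigma\tilde g''(\rho),\qquad \mathfrak v_n=\mm\beta_n\tilde g'(\rho).$$
Given a spatial scale $X_n$, the fluctuation field acts on Schwartz functions by
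$$\Y^n_t(H)=\frac1{\sigma\sqrt{X_n}}\sum_xH\Big(\frac{x-\mathfrak v_nnt}{X_n}\Big)\big(\eta_{nt}(x)-\rho\big).$$

\subsection{Results}
Let $\mu$ be the law of standard white noise on $\R$. For $\zeta>0$, let $\uu^{\zeta,b}$ be the $\mu$-stationary Markov process associated with \eqref{fsbe}. We define it by its semigroup on $L^2(\mu)$, constructed in Subsection \ref{gauss}. This is the semigroup through which uniqueness of energy solutions is proved in \cite{GP20,GPP,CCGO}. For $b=0$ the process is the fractional Ornstein--Uhlenbeck process.

Let $\mathfrak h_t$ be the KPZ fixed point in the normalization of \cite{MQR}, started from a two-sided Brownian motion with variance $2|x|$. For $b\neq0$, put
$$\uu^{0,b}_t=-\operatorname{sgn}(b)\,2^{-1/2}\,\partial_x\mathfrak h_{2\sqrt2|b|t}.$$
This is also a $\mu$-stationary Markov process. We write $\Y^n\Rightarrow\uu$ if the vectors $(\Y^n_{t_i}(H_i))_{i\le j}$ converge in law to $(\uu_{t_i}(H_i))_{i\le j}$, for all times $t_i\ge0$ and Schwartz functions $H_i$.

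\begin{theorem}\label{main}
Suppose that $\beta_nn^{\gamma_*}\to0$.
\begin{enumerate}
\item If $b_0\beta_nn^{\gamma_c}\to b\in\R$ and $X_n=n^{1/\alpha}$, then $\Y^n\Rightarrow\uu^{\zeta_0,b}$.
\item If $b_0\ne0$, $\beta_nn^{\gamma_c}\to\infty$ and $X_n=(n\beta_n)^{2/3}$, then $\Y^n\Rightarrow\uu^{0,b_0}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\alpha\le5/3$ the only restriction is $\beta_n\to0$, at any rate. The proof applies along subsequences, so a diagonal argument gives a statement about fixed asymmetry. If $\alpha\le 5/3$, $b_0\neq0$, $\beta_n\equiv\beta$ and $X_n=(n\beta)^{2/3}$, then
$$\lim_{\beta\downarrow0}\limsup_{n\to\infty}\big|\E\,\Phi\big((\Y^n_{t_i}(H_i))_i\big)-\E\,\Phi\big((\uu^{0,b_0}_{t_i}(H_i))_i\big)\big|=0$$
for every bounded continuous $\Phi$. At a density where $\tilde g''(\rho)=0$, part (1) gives a Gaussian limit even when $\beta_n\gg n^{-\gamma_c}$.
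\end{remark}

\begin{remark}\label{limits}
We expect part (2) to hold for all $\beta_n\gg n^{-\gamma_c}$, including constant $\beta_n$. We do not prove this. For $\beta_n=\beta n^{-\gamma}$, the cases left open are $\gamma=0$, and $0<\gamma\le\gamma_*$ when $\alpha>5/3$. Also, our convergence is that of finite-dimensional distributions. We do not prove tightness in path space, which in the Burgers regime is given by \cite{S} under its spectral gap hypothesis.
\end{remark}

\section{Proofs}\label{proofs}

Subsections \ref{gauss} and \ref{inviscid} concern the continuum equation. Subsections \ref{maps}--\ref{comparison} compare it with the particle system, and Subsection \ref{ident} proves Theorem \ref{main}.

\subsection{The Gaussian generators}\label{gauss}
We identify $L^2(\mu)$ with the symmetric Fock space $\F$ over $L^2(\R)$. The exponential vector $e(\phi)$ is $\exp(\uu(\phi)-\frac12\int\phi^2)$. The annihilation operators are given by $a(k)e(\phi)=\hat\phi(k)e(\phi)$, with the unitary Fourier transform. Write $d\Gamma(m)=\int m(k)a(k)^*a(k)\,dk$ and $\N=d\Gamma(1)$. For real $w,u$, define
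\begin{align*}
\D_m(w,u)&=\int m(k)\<a(k)w,a(k)u\>\,dk,\qquad \D_m(u)=\D_m(u,u),\\
\A_+(w,u)&=\frac1{\sqrt{2\pi}}\iint i(k_1+k_2)\<a(k_1)a(k_2)w,a(k_1+k_2)u\>\,dk_1dk_2,
\end{align*}
and $\A(w,u)=\A_+(w,u)-\A_+(u,w)$. In real space, $\A$ is the form of $\int[a^{*2}\,\partial a+a^*\,\partial(a^2)]\,dx$, the formal generator of $\partial_t\uu=-\partial_x\uu^2$.

Let $m(k)=\varepsilon k^2+\zeta|k|^\alpha$ with $\varepsilon,\zeta\ge0$ not both zero. Let $\HH_m$ be the space with norm $\|u\|_m^2=\|u\|^2+\D_m(u)$. A vector is called \emph{finite} if it has a bounded number of particles. Throughout, $\chi$ is a fixed Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\begin{lemma}\label{wellposed}
For every bounded linear functional $F$ on $\HH_m$, there is a unique $u\in\HH_m$ such that
\begin{equation}\label{weak}
\<w,u\>+\D_m(w,u)-b\A(w,u)=F(w)\quad\text{for all finite }w\in\HH_m.
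\end{equation}
It satisfies $\|u\|_m^2=F(u)$.
\end{lemma}

\begin{proof}
Since $3-\alpha\le\alpha$,
$$P^2\int\frac{dk}{1+m(k)+m(P-k)}\le C_mP^2(1+|P|)^{1-\alpha}\le C_m\,m(P).$$
Let $w_j,u_j$ denote $j$-particle components. The Schwarz inequality with the weight $1+m(k_1)+m(k_2)$ gives
\begin{equation}\label{graded}
|\A_+(w_{j+1},u_j)|\le C_m(j+1)\|w_{j+1}\|_m\,\D_m(u_j)^{1/2}.
\end{equation}
Hence, for $w,u\in\HH_m$,
\begin{equation}\label{cut}
\A(\chi(\N/N)w,u)-\A(w,\chi(\N/N)u)\to0\qquad(N\to\infty),
\end{equation}
because the difference is bounded by a multiple of the tail of the convergent series $\sum_j(\|w_j\|_m^2+\|u_j\|_m^2)$. By antisymmetry, $\A(\chi(\N/N)u,u)\to0$. Testing \eqref{weak} with $\chi(\N/N)u$ therefore gives $\|u\|_m^2=F(u)$, and uniqueness. For existence, apply the Lax--Milgram lemma on $\{\N\le N\}$ and take a weak limit.
\end{proof}

For $F=\<\cdot,f\>$, write $u=R_{\varepsilon,\zeta}f$. By the lemma, $R_{\varepsilon,\zeta}=(1-\LL_{\varepsilon,\zeta})^{-1}$ for a maximal dissipative operator with $\<u,\LL_{\varepsilon,\zeta}u\>=-\D_m(u)$. Its semigroup commutes with translations. By \eqref{cut}, its adjoint is obtained by changing the sign of $b$. The semigroup of $\uu^{\zeta,b}$ is $e^{t\LL_{0,\zeta}}$.

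Let $\zeta>0$. Taking weak limits in \eqref{weak} and using uniqueness, we see that $R_{\varepsilon,\zeta}\to R_{0,\zeta}$ weakly as $\varepsilon\downarrow0$. In the same way $R_{0,\zeta}$ is weakly continuous in $b$, and the identity $\|u\|_m^2=\<u,f\>$ makes this continuity strong.

We use two known facts for $b\ne0$.
\begin{itemize}
\item[(K1)] For $\varepsilon>0$, let $\mathsf h$ be the Cole--Hopf solution of $\partial_t\mathsf h=\varepsilon\partial_x^2\mathsf h-b(\partial_x\mathsf h)^2+\sqrt{2\varepsilon}\,\dot{\mathcal W}$, started from a two-sided Brownian motion. Its slope is a $\mu$-stationary Markov process with semigroup $e^{t\LL_{\varepsilon,0}}$. See \cite{GP18}, \cite[Section 5.3]{GP20} and \cite{GPP}. The generator constructed there is a restriction of $\LL_{\varepsilon,0}$, and so equals it by maximality.
\item[(K2)] As $\varepsilon\downarrow0$, these semigroups converge strongly in $L^2(\mu)$ to that of $\uu^{0,b}$. See \cite{Wu} and \cite[Section 4.1]{GGP}.
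\end{itemize}
We denote the generator of $\uu^{0,b}$ by $\LL_{0,0}$, and put $R_{0,0}=(1-\LL_{0,0})^{-1}$.

\subsection{Vanishing fractional dissipation}\label{inviscid}
Fix $b\ne0$. The aim of this subsection is the following.

\begin{proposition}\label{vanish}
$R_{0,\zeta}\to R_{0,0}$ strongly as $\zeta\downarrow0$.
\end{proposition}

Let $\mathcal C$ consist of the functions $\Phi(\uu(\phi_1),\dots,\uu(\phi_j))$ with $\Phi\in C_b^\infty$ and $\phi_i\in C_c^\infty$. For $u\in\HH_{k^2}$, let $\nabla_xu$ be the function with Fourier transform $-ik\,a(k)u$. It is the derivative of $u$ with respect to the height at $x$. We have $\|\nabla u\|_2^2=\D_{k^2}(u)$, where $\|\cdot\|_2$ is the norm of $L^2(dx\otimes\mu)$.

\begin{lemma}\label{positive}
Let $\varepsilon>0$, $\zeta\geq0$, and let $R$ be $R_{\varepsilon,\zeta}$ or its adjoint. Let $f$ be the sum of an element of $\mathcal C$ and a functional $\uu(\phi)$ with $\phi$ Schwartz. Suppose that $\int|\nabla_xf|\,dx\le C_0$ and $\nabla_xf\ge-c$ for constants $C_0,c\geq0$. Then
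$$\int|\nabla_xRf|\,dx\le C_0\ \text{ a.s.},\qquad \E(\nabla_xRf)_-\le c\ \text{ for a.e. }x.$$
Moreover, $\|Rf\|_\infty\le\|f\|_\infty$.
\end{lemma}

\begin{proof}
Let $O_\delta=\exp(-\delta\zeta\,d\Gamma(|k|^\alpha))$. On heights, this Markov operator acts by $\mathsf h\mapsto p_\delta*\mathsf h+W$. Here $p_\delta$ is a symmetric stable density, and $W$ is an independent stationary Gaussian process with spectral density $(1-e^{-2\delta\zeta|k|^\alpha})/k^2$. Run the Cole--Hopf flow, and apply this map at the points of a Poisson process of rate $1/\delta$. By (K1), the slope is $\mu$-stationary with generator $\LL_{\varepsilon,0}+\delta^{-1}(O_\delta-1)$. Let $R^\delta$ be its resolvent at $1$. When $\zeta=0$, no such maps are needed.

The derivative of a Cole--Hopf step with respect to bounded perturbations of the height is a probability kernel, the polymer measure \cite[Lemma 3.1]{GGP}. The derivative of each Gaussian step is convolution with $p_\delta$. Thus the derivative of $\mathsf h_t(y)$ with respect to $\mathsf h_0$ is a random probability measure $\mathsf k_t(y,dx)$. Translation invariance gives $\E\int\mathsf k_t(y,dx)\,dy=dx$. By the chain rule,
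$$\nabla_xR^\delta f\,dx=\int_0^\infty e^{-t}\,\E\Big[\int\nabla_yf(\uu_t)\,\mathsf k_t(y,dx)\,dy\,\Big|\,\uu_0\Big]dt.$$
All three assertions follow for $R^\delta$.

The vector $u^\delta=R^\delta f$ satisfies
$$\|u^\delta\|_{\varepsilon k^2}^2+\delta^{-1}\<u^\delta,(1-O_\delta)u^\delta\>\le\|f\|^2,$$
and $\delta^{-1}(1-O_\delta)$ increases to $\zeta\,d\Gamma(|k|^\alpha)$ as $\delta\downarrow0$. Every weak limit point in $\HH_{k^2}$ therefore belongs to $\HH_m$ and solves \eqref{weak}. So $u^\delta\to Rf$ weakly in $\HH_{k^2}$. The three assertions define closed convex sets, and pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
\emph{Step 1: a majorant.} Let $\psi$ be the standard Gaussian density, and $\psi_r=r^{-1}\psi(\cdot/r)$. Let $f_r$ be the linear functional with $\nabla f_r=\psi-\psi_r$. As $r\to\infty$, the family $f_r$ is Cauchy for $\D_m$, since $\alpha>1$.

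Take $\varepsilon>0$ and $R=R_{\varepsilon,\zeta}$. The difference $Rf_r-f_r$ solves \eqref{weak} with $F=-\D_m(\cdot,f_r)+b\A(\cdot,f_r)$. By \eqref{graded}, this difference is Cauchy in $\HH_m$. Hence $q=\lim_r\nabla Rf_r$ exists in $\|\cdot\|_2$, and so does
$$V(\varepsilon,\zeta)=\lim_r\<f_r,f_r-Rf_r\>=\lim_r\big(\|Rf_r-f_r\|^2+\D_m(Rf_r)\big)\ge\varepsilon\|q\|_2^2.$$
Define $q^*$ in the same way from $R^*$. The value of $V$ is unchanged.

Let $f\in\mathcal C$ satisfy $|\nabla f|\le\psi$. Every element of $\mathcal C$ is a multiple of such a function. Applying Lemma \ref{positive} to $f_r$ and to $f_r\pm f$, and using $\|\psi_r\|_\infty\to0$, we get
\begin{equation}\label{dom}
|\nabla Rf|\le q,\qquad|\nabla R^*f|\le q^*,\qquad\int q\,dx\le2,\qquad\int q^*dx\le2.
\end{equation}

\emph{Step 2: monotonicity in the dissipation.} Consider parameters $0<\varepsilon_0\le\varepsilon_1$ and $0\le\zeta_0'\le\zeta_1'$, with symbols $m_0,m_1$ and resolvents $R_0,R_1$. For random functions $p,p'$, put
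$$[p,p']=\int\frac{m_1(k)-m_0(k)}{k^2}\,\E\big[\overline{\hat p(k)}\,\hat p'(k)\big]dk.$$
On functions whose $L^1(dx)$ norms are a.s.\ bounded by a fixed constant, this form is finite and continuous for $\|\cdot\|_2$, because $|k|^{\alpha-2}$ is integrable at zero. Also, $|k|^{\alpha-2}$ is the increasing limit of $(\delta+k^2)^{\alpha/2-1}$, the Fourier transform of a positive Bessel kernel. Consequently $|[p,p']|\le[\,|p|,|p'|\,]$, and the form is increasing on nonnegative functions.

Let $f,f'$ be as in Lemma \ref{positive}. By that lemma, $R_0f$ and $R_1^*f'$ both lie in $\HH_{m_1}$. Test the equation for each against a cutoff of the other, and use \eqref{cut}. This gives
$$\<f',(R_0-R_1)f\>=[\nabla R_1^*f',\nabla R_0f].$$
Taking $f=f'=f_r$ and letting $r\to\infty$, we find $V_1-V_0=[q_1^*,q_0]$. With \eqref{dom}, it follows that
\begin{equation}\label{sandwich}
|\<f',(R_0-R_1)f\>|\le V(\varepsilon_1,\zeta_1')-V(\varepsilon_0,\zeta_0')
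\end{equation}
for $f,f'\in\mathcal C$ with $|\nabla f|,|\nabla f'|\le\psi$. In particular $V$ is nondecreasing in both variables. Since $V\ge0$, the limit $V(0+,0)$ exists. For $\zeta\le1$, the formula for $V_1-V_0$ and the bounds $\varepsilon\|q\|_2^2,\varepsilon\|q^*\|_2^2\le V(\varepsilon,1)$ also give
$$V(\varepsilon,\zeta)-V(\varepsilon,0)\le C_\varepsilon\zeta.$$

\emph{Step 3: weak convergence.} For $0<\varepsilon<\varepsilon'$, \eqref{sandwich} and monotonicity yield
$$|\<f',(R_{\varepsilon,\zeta}-R_{\varepsilon,0})f\>|\le V(\varepsilon',\zeta)-V(\varepsilon,0).$$
Let $\varepsilon\downarrow0$ and use (K2). We obtain
$$|\<f',(R_{0,\zeta}-R_{0,0})f\>|\le C_{\varepsilon'}\zeta+V(\varepsilon',0)-V(0+,0).$$
Letting $\zeta\downarrow0$ and then $\varepsilon'\downarrow0$ proves weak convergence.

\emph{Step 4: compactness.} It suffices to show that, for $f$ as above, the functions $u=R_{\varepsilon,\zeta}f$ with $0<\varepsilon\le1$ and $\zeta\le1$ form a precompact set.

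The compression of $R$ to the first chaos is a Fourier multiplier $S(k)$ with $|S|\le1$. Fatou's lemma gives
$$\int(1-\operatorname{Re}S(k))e^{-k^2}k^{-2}\,dk\le2\pi V(1,1).$$
Moreover $\int e^{-ikx}\E q(x)\,dx=S(k)e^{-k^2/2}$, so the nonnegative function $\E q$ has mass at most one. Therefore
$$\int\E q(x)\int_{-1}^1\frac{1-\cos kx}{k^2}\,dk\,dx\le C.$$
By \eqref{dom}, $\E\int(1+|y|)|\nabla_yu|\,dy\le C$ uniformly.

We have $\int\nabla_yu\,dy=0$, since $\widehat{\nabla u}(k)$ is continuous and $\widehat{\nabla u}(k)/k$ is square integrable on each chaos. The Malliavin derivative of $u$ is thus $\int\nabla_yu\;I_y\,dy$, where $I_y$ is the signed indicator of the interval from $0$ to $y$. The set $\{I_y/(1+|y|)\}$ is precompact in $L^2(\R)$.

Choose finite-rank orthogonal projections $\mathsf p_N$ increasing to the identity of $L^2(\R)$. Apply the Gaussian $L^1$ Poincar\'e inequality \cite[Theorem 2.2]{Pi} conditionally on $\mathsf p_N\uu$. It gives
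$$\E\big|u-\E[u\,|\,\mathsf p_N\uu]\big|\le C\sup_y\frac{\|(1-\mathsf p_N)I_y\|}{1+|y|}\longrightarrow0,$$
uniformly in $u$. For fixed $N$, the conditional expectations are bounded and have gradients bounded in $L^1$. They are precompact in $L^1(\mu)$ by Rellich's theorem. Since $|u|\le\|f\|_\infty$, precompactness in $L^2(\mu)$ follows.
\end{proof}

\subsection{Local equilibrium maps}\label{maps}
We now turn to the particle system. Write $\beta=\beta_n\le1$, and fix $\kappa\in(0,1]$. Constants below do not depend on $\beta$ or $\kappa$. They do not depend on the small parameter $M$ unless this is indicated.

\subsubsection{Functions of one site}
Put $\xi(k)=(k-\rho)/\sigma$ and
$$Dh(k)=h(k+1)-h(k),\qquad D^*h(k)=\theta^{-1}g(k)h(k-1)-h(k).$$
These operators are adjoint under $\nu$. We write $D_x,D_x^*$ for their action on the variable $\eta(x)$.

Since $\theta<\liminf g$, there is $\vartheta<1$ with $\nu(j)\le C\vartheta^{j-k}\nu(k)$ for $j\ge k$. Let $\G_i\subset L^2(\nu)$ be the Banach space with norm $\sup_k|h(k)|(1+k)^{-i}\vartheta^{k/4}$. By (LIP), $D^*$ is bounded from $\G_i$ to $\G_{i+1}$. If $\nu(h)=0$, then $h=D^*h^\flat$, where
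$$h^\flat(k)=\frac1{\nu(k)}\sum_{j>k}h(j)\nu(j),\qquad\nu(h^\flat)=\sigma\,\nu(\xi h).$$
The map $h\mapsto h^\flat$ is bounded on $\G_i$. Call a family $h_z$ \emph{admissible} if it is analytic near $z=0$ with values in some $\G_i$. Call it \emph{centered} if also $\nu(h_z)=0$.

Let $E_z$ be the density, with respect to $\nu$, of the marginal of $\nu_{\rho+\sigma z}$. It is admissible, with
$$\nu(E_z)=1,\qquad\nu(\xi E_z)=z,\qquad\partial_zE_z|_{z=0}=\xi,\qquad DE_z=\Big(\frac{\tilde g(\rho+\sigma z)}\theta-1\Big)E_z.$$
Any centered $h_z$ can be written as $\nu(h_z^\flat)D^*E_z+D^*h_z'$ with $h_z'$ centered. Applying this three times gives
\begin{equation}\label{expE}
\partial_zE_z=\sigma D^*E_z+c_2(z)D^{*2}E_z+c_3(z)D^{*3}E_z+D^{*3}h_z,
\end{equation}
with $c_2,c_3$ analytic and $h_z$ centered. Pair \eqref{expE} with $\xi^2$ at $z=0$. Since $\nu(\xi^3)=\sigma^{-1}\,d\sigma^2/d\rho$ and $\sigma^2=\tilde g/\tilde g'$, we find
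\begin{equation}\label{c2}
c_2(0)=-\frac{\sigma^3\tilde g''(\rho)}{2\tilde g'(\rho)}.
\end{equation}

We need a second family, for which the coefficients in \eqref{expE} do not depend on $z$. Put $\mathsf C=\sigma D^*+c_2(0)D^{*2}+c_3(0)D^{*3}$ and
$$E'_z=1+z\xi+\tfrac12z^2\mathsf C^21+\tfrac16z^3\mathsf C^31.$$
By \eqref{expE} at $z=0$, we have $\xi-\mathsf C1=D^{*3}h_0$. Also,
$$\partial_zE_z'-\mathsf CE_z'=(1-z\mathsf C)(\xi-\mathsf C1)-\tfrac16z^3\mathsf C^41.$$
Hence, with $h'_z,h''_z$ centered and polynomial in $z$,
\begin{equation}\label{expE'}
\begin{aligned}
\partial_zE_z'&=\sigma D^*E'_z+c_2(0)D^{*2}E'_z+c_3(0)D^{*3}E'_z+D^{*3}h'_z,\\
\partial_z^2E_z'&=\sigma^2D^{*2}E'_z+2\sigma c_2(0)D^{*3}E'_z+D^{*3}h''_z.
\end{aligned}
\end{equation}
Let $\mathcal K$ be the orthogonal complement of $\{1,\xi\}$ in $L^2(\nu)$. Every convex combination $B$ of $E$ and $E'$ has the form $B_z=1+z\xi+z^2\tilde B_z$, with $\tilde B_z\in\mathcal K$ admissible.

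\subsubsection{Maps from Fock space}
Identify $\ell^2(\Z)$ with the functions whose Fourier transform is supported in $[-\pi,\pi]$. Let $\F^\circ\subset\F$ be the corresponding Fock space. For $x\in\Z$, define $a_xe(\phi)=\phi(x)e(\phi)$ on $\F^\circ$. Set
$$\<k\>=\kappa+|k|,\qquad\omega(k)=(\kappa+|k|\wedge\pi)^{1/3}<2,\qquad\M=d\Gamma(\omega),$$
and $\F_M=1(\M\le M)\F^\circ$. Vectors in $\F_M$ are finite, and $\F_M$ is invariant under $a_x$. If $M\le1$, then $1(\M\le M)\F=\F_M$, and the momenta of such a state satisfy
\begin{equation}\label{band}
\sum_i|k_i|\le M^3.
\end{equation}
Since $\int_{-\pi}^\pi\omega^{-2}\le C$, the Schwarz inequality gives, for $u\in\F_M$,
\begin{equation}\label{abounds}
\|a_xu\|\le C\sqrt M\|u\|,\qquad\sum_x\|a_x^2u\|^2\le CM^2\|u\|^2.
\end{equation}
Thus an admissible $h$ defines a bounded operator $h(a_x):\F_M\to L^2(\nu)\otimes\F_M$ when $M$ is small, and for all $M$ when $h$ is a polynomial.

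We consider two cases. In the first, $M\le M_0$ for a small constant $M_0\le1$, and $B$ is any convex combination of $E$ and $E'$. In the second, $M=5$ and $B=E'$, and all one-site families are polynomial. Define $J_B$ and, for centered $h$, the map $J^h_{B,x}$ by
$$J_Be(\phi)=\prod_yB_{\phi(y)}(\eta(y)),\qquad J^h_{B,x}e(\phi)=h_{\phi(x)}(\eta(x))\prod_{y\ne x}B_{\phi(y)}(\eta(y)).$$
Identities on exponential vectors are read term by term in powers of $\phi$. They then define the maps on finite vectors. Since $a_x^*e(\phi)=\partial_{\phi(x)}e(\phi)$, we have $J_Ba_x^{*j}=J_{B,x}^{\partial_z^jB}$. We abbreviate $J=J_E$ and $J'=J_{E'}$.

\begin{lemma}\label{insert}
In both cases, $J_B:\F_M\to L^2(\nu_\rho)$ has norm at most $C$. For $M\le M_0$, $\|J-J'\|\le CM$ on $\F_M$. Further, let $0\le\ell\le3$, and let $h\in\G_i$ be centered and independent of $z$. For finitely supported $F:\Z^\ell\times\Z\to\F_M$,
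$$\Big\|\sum_{y,x}D^*_{y_1}\cdots D^*_{y_\ell}J^h_{B,x}F_{y,x}\Big\|^2\le C\|h\|_{\G_i}^2\int_{[-\pi,\pi]^{\ell+1}}\frac{\|\hat F(k)\|^2}{\omega(k_1)\cdots\omega(k_{\ell+1})}\,dk.$$
The analogous bound holds with $J_B$ in place of $J^h_{B,x}$ and no index $x$.
\end{lemma}

\begin{proof}
Let $\F^\perp$ be the Fock space over $\ell^2(\Z;\mathcal K)$, with number operator $\N^\perp$. Then $\F^\perp\otimes\F^\circ$ is the Fock space over $\ell^2(\Z;\mathcal K\oplus\mathbb C\xi)$. Projection onto the states with at most one particle at each site gives a contraction $\Pi$ into $L^2(\nu_\rho)$, with $\Pi e(f)=\prod_x(1+f_x(\eta(x)))$.

Define $Q:\F_M\to\ell^2(\Z;\mathcal K)\otimes\F_M$ by $(Qu)_x=\tilde B(a_x)a_x^2u$. By \eqref{abounds}, $\|Q\|\le CM$. Put $\tilde J=\bigoplus_j(j!)^{-1/2}Q^j$. On exponential vectors one checks that $J_B=\Pi\tilde J$. The series defining $\tilde J$ shows that $(1+\N^\perp)^2\tilde J$ is bounded, and that $\|J_B-\Pi\|\le CM$ for small $M$. This proves the first two assertions.

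For the last one, group the indices $y_1,\dots,y_\ell,x$ into blocks of equal value. At the site of a block, the factor $B$ is replaced by $D^{*j}B$ with $j\ge1$, or by $D^{*j}h$ with $j\geq 0$. All these functions are centered. Such a replacement amounts to applying a creation operator at that site between $\tilde J$ and $\Pi$. The requirement that different blocks occupy different sites can be dropped, because $\Pi$ annihilates the other terms.

For a block with at least two indices, the inserted function lies in $\mathcal K$. For a block with one index, it is a multiple of $\xi$, with a coefficient independent of $z$, plus a function in $\mathcal K$. Indeed, $\nu(\xi D^*B_z)=1/\sigma$.

Creation of a particle in $\mathcal K$ is bounded in the unweighted $\ell^2$ norm of its variable, at the cost of a factor $(1+\N^\perp)^{1/2}$. The restriction to a diagonal, and the operators $a_x$ which carry the dependence on $z$, are bounded in the same norm. Creation of a particle of type $\xi$ is controlled by
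$$\Big|\Big\<w,\sum_xa_x^*G_x\Big\>\Big|^2\le\<w,\M w\>\int\omega(k)^{-1}\|\hat G(k)\|^2dk.$$
Each such creation raises $\M$ by at most $2$. Multiplying these bounds, and using $\omega^{-1}\ge1/2$, completes the proof.
\end{proof}

\subsection{Trace estimates}\label{traces}
For bounded local $v$, and for $u\in\F$, put
$$\D(v)=-\<v,Lv\>=\frac\theta2\sum_{x,y}s(y-x)\|D_yv-D_xv\|^2,$$
$$\|v\|_1^2=\D(v)+\kappa^{\alpha-1/3}\|v\|^2,\qquad\|u\|_1^2=\D_{|k|^\alpha}(u)+\kappa^{\alpha-1/3}\|u\|^2.$$
The formula for $\D$ is a case of \eqref{form} below. For families $F=(F_x)_{x\in\Z}$ of Fock vectors, write
$$(F,G)=\sum_x\<F_x,G_x\>,\qquad\|F\|_{(r)}^2=\int_{-\pi}^\pi\<P\>^r\|\hat F(P)\|^2dP.$$
Let $\partial$ be the multiplier $iP$ on $[-\pi,\pi]$. Define
$$T^\ell_x=J^*D_x^\ell v\in\F_M,\qquad T'^\ell_x=J'^*D_x^\ell v\in\F_5,\qquad U^j_x=a_x^ju.$$
Finally, put
$$r_1=\alpha,\quad r_2=\alpha-\tfrac23,\quad r_3=\alpha-\tfrac43,\quad r_j=0\ \ (j\ge4),\qquad\Lambda=\kappa^{-(\alpha-5/3)_+}.$$

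\begin{lemma}\label{trace}
Let $M\le M_0$, $u\in\F_M$, and let $v$ be bounded and local.
\begin{itemize}
\item[(a)] For $\ell\le3$ and $j\geq1$,
$$\|T^\ell\|_{(r_\ell)}+\|T'^\ell\|_{(r_\ell)}\le C\|v\|_1,\qquad\|U^j\|_{(r_j)}\le C(C\sqrt M)^{(j-4)_+}\|u\|_1.$$
\item[(b)] If $h$ is one of the remainders in \eqref{expE} and \eqref{expE'}, and $B$ is the corresponding family, then
$$\Big|\sum_x\<D_x^3v,J^h_{B,x}F_x\>\Big|\le C\|v\|_1\|F\|_{(0)}.$$
Here $F_x\in\F_M$ for $B=E$, and $F_x\in\F_5$ for $B=E'$.
\item[(c)] If $\ell\le3$ and $\ell+j\ge4$, then
$$|(T^\ell,\partial U^j)|+|(T'^\ell,\partial U^j)|\le C\Lambda(C\sqrt M)^{(j-4)_+}\|v\|_1\|u\|_1.$$
\item[(d)] If $\ell+j=3$ and $\ell,j\geq1$, then $|(T^\ell-T'^\ell,\partial U^j)|\le C\Lambda\|v\|_1\|u\|_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the tensors
$$Z_y=J_B^*D_{y_1}\cdots D_{y_\ell}v,\qquad Z^h_{y,x}=(J^h_{B,x})^*D_{y_1}\cdots D_{y_\ell}v,$$
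where $h$ is centered and independent of $z$. Both are finitely supported and symmetric in $y$. Let $K=\max_{i\le\ell}\<k_i\>$. We claim that
\begin{equation}\label{tensor}
\int K^{\alpha-1/3}\prod_i\omega(k_i)\,\|\hat Z(k)\|^2dk\le C\|v\|_1^2.
\end{equation}
The same holds for $Z^h$, with an extra factor $\|h\|_{\G_i}^2$. In that case the product includes the frequency dual to $x$, but $K$ does not.

To see this, apply the dual form of Lemma \ref{insert} to $D_{y_1}v-D_{y_1'}v$, and sum against $s(y_1-y_1')$. This bounds the integral with weight $|k_1|^\alpha\prod_{i\ne1}\omega(k_i)$ by $C\D(v)$. Applied to $v$ itself, the lemma bounds the integral with weight $\prod_i\omega(k_i)$ by $C\|v\|^2$. Now use symmetry and
\begin{equation}\label{mass}
\<k\>^\alpha\le C\big(|k|^\alpha+\kappa^{\alpha-1/3}\omega(k)\big).
\end{equation}
The tensor $a_{y_1}\cdots a_{y_\ell}u$, for $\ell\le4$, also satisfies \eqref{tensor}, with $\|u\|_1$ on the right. This follows directly from $\M\le M$ and \eqref{mass}.

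Restricting a tensor to the diagonal means integrating its Fourier transform over $\sum_ik_i=P$ modulo $2\pi$. We use the Schwarz inequality with the weight in \eqref{tensor}. For $\ell\ge2$, uniformly in $P$,
\begin{equation}\label{shell}
\int_{|k_1|,\dots,|k_{\ell-1}|\le\lambda}\frac{dk_1\cdots dk_{\ell-1}}{\omega(k_1)\cdots\omega(k_{\ell-1})\,\omega(P-\sum_{i<\ell}k_i)}\le C\lambda^{(2\ell-3)/3}.
\end{equation}
Indeed, one integration gives $C\lambda^{1/3}$ by the Schwarz inequality, and each of the others gives $C\lambda^{2/3}$. So the shell $\lambda/2<K\le\lambda$ contributes at most $C\lambda^{2(\ell-1)/3-\alpha}$ to the integral of the reciprocal weight.

For $\ell=2,3$, only dyadic $\lambda\ge\<P\>/\ell$ occur, and the sum is at most $C\<P\>^{-r_\ell}$. For $\ell=4$ the exponent is $2-\alpha>0$, and the sum over all dyadic $\lambda\le C$ is bounded. The case $\ell=1$ is \eqref{tensor} itself. Higher powers $a_x^j$ are handled by \eqref{abounds}. This proves (a).

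The computation for $\ell=4$ also bounds the $\ell^2$ norm of $Z^h_{x,x,x,x}$, where the last index is the inserted one. It did not require that frequency to be included in $K$. Expanding $h_z=\sum_iz^ih_i$, and writing $J_{B,x}^h=\sum_iJ_{B,x}^{h_i}a_x^i$, gives (b).

For (c), note that $r_\ell+r_j\le\max\{2,2\alpha-\frac43\}$ when $\ell+j\ge4$. Hence $|P|\<P\>^{-(r_\ell+r_j)/2}\le C\Lambda$, and (a) applies.

For (d), write $E_z-E'_z=z^2D^*h_z$. Here $h_z=\sum_iz^ih_i$ is centered, because $E_z-E'_z\in\mathcal K$. Interpolate through $B^t=tE+(1-t)E'$. This gives
$$(T^\ell-T'^\ell,\partial U^j)=\int_0^1\sum_i\sum_{x,y}\big\<Z^{h_i}_{x,\dots,x,y,y},\,a_y^i\,a_y^2(\partial U^j)_x\big\>\,dt.$$
The tensor is formed with $B^t$. It has $\ell$ indices $x$, one further derivative index $y$, and the inserted index $y$.

Take the trace in the two indices $y$ first. Let $K$ now refer to the first $\ell$ frequencies only. By \eqref{shell},
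$$\int\frac{\max(K,\<k'\>)^{1/3-\alpha}}{\omega(k')\,\omega(P'-k')}\,dk'\le CK^{2/3-\alpha}.$$
Thus \eqref{tensor} holds for the partial trace, summed over $y$, with $\alpha-\frac23$ in place of $\alpha-\frac13$. Taking the trace in $x$ as before, and treating $a_y^2U^j$ in the same way, we obtain
$$\sum_y\|Z^{h_i}_{\cdot,\dots,\cdot,y,y}\|_{(r_\ell-1/3)}^2\le C\|h_i\|^2\|v\|_1^2,\qquad\sum_y\|a_y^2U^j\|_{(r_j-1/3)}^2\le C\|u\|_1^2.$$
The two exponents add up to $2\alpha-\frac43$, and $|P|\<P\>^{2/3-\alpha}\le C\Lambda$. The sum over $i$ converges by \eqref{abounds}.
\end{proof}

\subsection{Comparison of the generators}\label{comparison}
Let $\LL$ be the operator $\LL_{0,\zeta_0}$ with $b=b_0\beta$. Put
$$\T=\mm\beta\tilde g'(\rho)\,d\Gamma(ik),\qquad\chi_M=\chi(\M/M).$$
Below, $o_M$ denotes a quantity which tends to zero with $M$, uniformly in $\beta$ and $\kappa$.

\begin{proposition}\label{generators}
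Let $M\le M_0$. For $v$ in the domain of $L^*$ and $f$ in the domain of $\LL$,
$$\big|\<L^*v,J\chi_Mf\>-\<v,J\T\chi_Mf\>-\<v,J'\chi_M\LL f\>\big|\le(o_M+C_M\beta\Lambda)\|v\|_1\|f\|_1.$$
\end{proposition}

\begin{proof}
By the core property, we may take $v$ bounded and local. Put $u=\chi_Mf$, so that $u\in\F_M$ and $\|u\|_1\le\|f\|_1$. We write $\approx$ for equality up to an error of the stated size.

\emph{Step 1: the zero-range generator.} Let $\mathsf P\phi(x)=\sum_yp(y-x)(\phi(y)-\phi(x))$. For a local function $F$, the relation $g(k+1)\nu(k+1)=\theta\nu(k)$ gives
$$\<v,LF\>=\theta\sum_{x,y}p(y-x)\,\E\big[(v+D_xv)(D_yF-D_xF)\big].$$
The term containing $v$ alone cancels, because $p$ is doubly stochastic. Therefore
\begin{equation}\label{form}
\<v,LF\>=\theta\sum_x\big\<D_xv,(\mathsf PD_\cdot F)_x\big\>.
\end{equation}
Write $\tilde g(\rho+\sigma z)=\theta+\sum_{j\ge1}\theta_jz^j$, so that $\theta_1=\sigma\tilde g'(\rho)$ and $\theta_2=\sigma^2\tilde g''(\rho)/2$. Taking $F=Je(\phi)$ and using the formula for $DE_z$, we get the exact identity
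$$\<L^*v,Ju\>=\sum_{j\ge1}\theta_j(T^1,\mathsf PU^j).$$
It extends from finitely supported $\phi$ to all of $\F_M$ by continuity.

The symbol of $\mathsf P$ is
$$-c_*|P|^\alpha(1+o(1))+i\mm\beta P+O(\beta|P|^\alpha),$$
and $U^j$ has frequencies $|P|\le M^3$ by \eqref{band}. By \eqref{abounds},
$$\|(a_x^j-a_y^j)u\|\le j(C\sqrt M)^{j-1}\|(a_x-a_y)u\|.$$
Summing against $s(y-x)$ gives $\||P|^{\alpha/2}U^j\|_{(0)}\le Cj(C\sqrt M)^{j-1}\|u\|_1$. So only $j=1$ matters in the terms of order $|P|^\alpha$. By Lemma \ref{trace}(c), only $j=1,2$ matter in the term $i\mm\beta P$. Hence
\begin{equation}\label{step1}
\<L^*v,Ju\>\approx-\zeta_0\sigma(T^1,|P|^\alpha U^1)+\mm\beta\theta_1(T^1,\partial U^1)+b\sigma(T^1,\partial U^2).
\end{equation}

\emph{Step 2: the characteristic frame.} We have $d\Gamma(ik)u=\sum_xa_x^*(\partial U^1)_x$. By \eqref{band} and the symmetry of $u$,
$$a_x^{j-1}(\partial U^1)_x=\frac1j(\partial U^j)_x.$$
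Insert \eqref{expE}, expand $c_2$ and $c_3$ in powers of $z$, and use Lemma \ref{trace}(b) and (c). The result is
$$\<v,J\T u\>\approx\mm\beta\tilde g'(\rho)\big[\sigma(T^1,\partial U^1)+c_2(0)(T^2,\partial U^1)\big].$$
By \eqref{c2}, $\mm\beta\tilde g'(\rho)c_2(0)=-b\sigma^2$. Subtracting from \eqref{step1},
\begin{equation}\label{step2}
\<L^*v,Ju\>-\<v,J\T u\>\approx-\zeta_0\sigma(T^1,|P|^\alpha U^1)+b\sigma(T^1,\partial U^2)+b\sigma^2(T^2,\partial U^1).
\end{equation}
On the right we may replace $T$ by $T'$. For the first term, this follows from $\|J-J'\|\le CM$ and the formula for $\D(v)$. For the other two, it is Lemma \ref{trace}(d).

\emph{Step 3: the Gaussian side.} Put $w=J'^*v\in\F_5$. By \eqref{expE'} and Lemma \ref{trace}(a) and (b), for $F_x\in\F_5$,
\begin{equation}\label{onecreation}
\Big|\Big\<v,J'\sum_xa_x^*F_x\Big\>-\sigma(T'^1,F)\Big|\le C\|v\|_1\|F\|_{(-r_2)}.
\end{equation}
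In particular, $|\<v,J'\sum_xa_x^*F_x\>|\le C\|v\|_1\|F\|_{(-\alpha)}$. Apply this to families with $\hat F(k)$ in the range of $1(\M+\omega(k)\le5)$, which contains $a(k)w$. By duality, and since $\|w\|\le C\|v\|$,
\begin{equation}\label{wenergy}
\|w\|_1\le C\|v\|_1.
\end{equation}

Define the lattice operator
$$\A^\circ u=\sum_x\big[a_x^*(\partial U^2)_x+a_x^{*2}(\partial U^1)_x\big]\in\F_5.$$
Since $\||P|^\alpha U^1\|_{(-r_2)}\le CM\|u\|_1$, \eqref{onecreation} gives
$$\D_{|k|^\alpha}(w,u)\approx\sigma(T'^1,|P|^\alpha U^1).$$
Similarly, \eqref{expE'} and Lemma \ref{trace}(b) and (c) give
$$b\<w,\A^\circ u\>\approx b\sigma(T'^1,\partial U^2)+b\sigma^2(T'^2,\partial U^1).$$
By \eqref{band}, $\<w,\A^\circ u\>$ and $\A(w,u)$ differ only by the terms in which $w$ has two momenta with $k_1+k_2=P\pm2\pi$ and $|P|\le1$. In these terms $|k_1|,|k_2|\ge2$, so they are bounded by $C\|w\|_1\|u\|_1$. Combining these facts with \eqref{step2},
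\begin{equation}\label{step3}
\<L^*v,Ju\>-\<v,J\T u\>\approx-\zeta_0\D_{|k|^\alpha}(w,\chi_Mf)+b\A(w,\chi_Mf).
\end{equation}

\emph{Step 4: the cutoff.} By the definition of $\LL$,
$$\<v,J'\chi_M\LL f\>=-\zeta_0\D_{|k|^\alpha}(w,\chi_Mf)+b\A(\chi_Mw,f).$$
In view of \eqref{wenergy} and \eqref{step3}, it remains to bound $\A(\chi_Mw,f)-\A(w,\chi_Mf)$ by $C_M\Lambda\|w\|_1\|f\|_1$. Only $1(\M\le5)f$ contributes to this difference. So it is enough to prove the bound for $\A_+$, for two arbitrary vectors $w,f$ in the range of $1(\M\le5)$ in $\F$.

Put $P=k_1+k_2$, $K=\max(\<k_1\>,\<k_2\>)$ and $\omega_i=\omega(k_i)$. The difference for $\A_+$ is the integral defining $\A_+(w,f)$, with the operator
$$\chi\Big(\frac{\M+\omega_1+\omega_2}M\Big)-\chi\Big(\frac{\M+\omega(P)}M\Big)$$
inserted in the scalar product. Its norm is at most $C_M\max(\omega_1,\omega_2)$. By \eqref{mass} and $\M\le5$,
$$\iint K^\alpha\min(\omega_1,\omega_2)\|a(k_1)a(k_2)w\|^2\le C\|w\|_1^2,\qquad\int\<P\>^\alpha\|a(P)f\|^2\le C\|f\|_1^2.$$
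Summing over dyadic values of $K\ge\<P\>/2$, we find
$$\frac{P^2}{\<P\>^\alpha}\int\frac{\max(\omega_1,\omega_2)^2}{K^\alpha\min(\omega_1,\omega_2)}\,dk_1\le\begin{cases}C\<P\>^{10/3-2\alpha},&|P|\le1,\\ C|P|^{3-2\alpha},&|P|>1.\end{cases}$$
Both expressions are at most $C\Lambda^2$. The Schwarz inequality finishes the proof.
\end{proof}

\begin{corollary}\label{semigroups}
For $M\le M_0$, $t\ge0$ and $f$ in the domain of $\LL$,
$$\|e^{tL}J\chi_Mf-J\chi_Me^{t\T}e^{t\LL}f\|\le(o_M+C_M\beta\Lambda)(1+t\kappa^{\alpha-1/3})\|f\|+CMt\|\LL f\|.$$
\end{corollary}

\begin{proof}
Take $v$ in the domain of $L^*$, and put $v_r=e^{(t-r)L^*}v$ and $f_r=e^{r\T}e^{r\LL}f$. The group $e^{r\T}$ commutes with $\LL$ and $\chi_M$, and $\T\chi_M$ is bounded. Therefore
$$\frac d{dr}\<v_r,J\chi_Mf_r\>=-\<L^*v_r,J\chi_Mf_r\>+\<v_r,J\T\chi_Mf_r\>+\<v_r,J\chi_M\LL f_r\>.$$
Replacing $J$ by $J'$ in the last term costs at most $CM\|v\|\|\LL f\|$. Now apply Proposition \ref{generators} and integrate over $[0,t]$. The energy identities bound $\int_0^t\|v_r\|_1^2\,dr$ and $\int_0^t\|f_r\|_1^2\,dr$ by $C(1+t\kappa^{\alpha-1/3})$ times $\|v\|^2$ and $\|f\|^2$, respectively.
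\end{proof}

\subsection{Identification}\label{ident}
Choose $\kappa$ so that $\kappa^{\alpha-1/3}=1/n$. Then $\Lambda=n^{\gamma_*}$, so $\beta_n\Lambda\to0$ by hypothesis. In both parts of the theorem, $X_n\to\infty$.

For $y\in\R$, let $\phi_n^y=X_n^{-1/2}\phi((\cdot-y)/X_n)$. Let $W_n^y$ be the unitary operator on $\F$ with $W_n^ye(\phi)=e(\phi_n^y)$. Put
$$I_n^y=J\chi_MW_n^y,\qquad Y_n^y(\phi)=\sum_x\phi_n^y(x)\,\xi(\eta(x)).$$
The operators $I_n^y$ are uniformly bounded. Suppose $f=\Phi(\uu(\phi_1),\dots,\uu(\phi_j))$, with $\Phi$ bounded and continuous and $\phi_i$ Schwartz. We write $f_n^y$ for the same function of the variables $Y_n^y(\phi_i)$.

\begin{lemma}\label{static}
For such $f$ and each $M\le M_0$, $\|I_n^yf-f_n^y\|\to0$ uniformly in $y$.
\end{lemma}

\begin{proof}
Let $\phi$ be a Schwartz function with $\hat\phi$ of compact support. For large $n$, $\chi_M$ acts as the identity on $W_n^ya^*(\phi)^j1$. The image of this vector under $J$ is the $j$th derivative at $z=0$ of $\prod_xE_{z\phi_n^y(x)}(\eta(x))$.

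Compare this product with $\exp(zY_n^y(\phi)-z^2\|\phi\|^2/2)$. Both are products of independent factors, and we have $\sum_x\phi_n^y(x)^2\to\|\phi\|^2$ and $\sum_x|\phi_n^y(x)|^3\to0$. So their squared norms and their scalar product all tend to $e^{|z|^2\|\phi\|^2}$, uniformly in $y$ and in complex $|z|\le1$. By Cauchy's formula and polarization, the assertion holds for polynomials in such variables $\uu(\phi)$.

These polynomials are dense in $L^2(\mu)$. The general case follows from the boundedness of $I_n^y$ and the central limit theorem, with convergence of moments, for the variables $Y_n^y(\phi)$.
\end{proof}

By density, the lemma has three consequences for every $u\in\F$, all uniform in $y$. First, changing $M$ changes $I_n^yu$ by $o(1)$ in norm. Second, $\E[I_n^yu]\to\int u\,d\mu$. Third, for $f$ as in the lemma,
\begin{equation}\label{product}
\|f_n^y\,I_n^yu-I_n^y(fu)\|\to0.
\end{equation}

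\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
By scaling, $G_n=n(W_n^y)^{-1}\LL W_n^y$ is the operator $\LL_{0,\zeta}$ with parameters
$$\zeta=\zeta_0\,nX_n^{-\alpha},\qquad b=b_0\,n\beta_nX_n^{-3/2}.$$
In part (1), the first parameter equals $\zeta_0$, and the second is $b_0\beta_nn^{\gamma_c}$, which converges. In part (2), the second equals $b_0$, and the first is $\zeta_0(\beta_nn^{\gamma_c})^{-2\alpha/3}$, which tends to zero.

Let $G$ be the generator of the claimed limit. Then $(1-G_n)^{-1}\to(1-G)^{-1}$ strongly. In part (1) this is the continuity in $b$ from Subsection \ref{gauss}, and in part (2) it is Proposition \ref{vanish}. By the Trotter--Kato theorem, $e^{tG_n}\to e^{tG}$ strongly.

We claim that, for $u\in\F$ and $t\ge0$,
\begin{equation}\label{dynamic}
\sup_y\big\|e^{ntL}I_n^yu-I_n^{y-\mathfrak v_nnt}e^{tG}u\big\|\to0.
\end{equation}
By density, we may take $u=(1-G)^{-1}u'$. Put $u_n=(1-G_n)^{-1}u'$, so that $u_n\to u$ and $\|G_nu_n\|\le2\|u'\|$. Apply Corollary \ref{semigroups} at time $nt$ to $W_n^yu_n$, and note that $e^{nt\T}W_n^y=W_n^{y-\mathfrak v_nnt}$. The upper limit in \eqref{dynamic} is then at most
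$$\big(o_M(1+t)+CMt\big)\|u'\|.$$
This upper limit does not depend on $M$, by the first consequence of Lemma \ref{static}. Letting $M\downarrow0$ proves \eqref{dynamic}.

Finally, take $0\le t_1\le\dots\le t_j$ and functions $f_1,\dots,f_j$ as in Lemma \ref{static}. Use the Markov property, and apply \eqref{dynamic} and \eqref{product} alternately, starting from the last time. We obtain
$$\E\prod_{i=1}^jf_i(\Y^n_{t_i})\longrightarrow\int f_1\,e^{(t_2-t_1)G}\big(f_2\cdots e^{(t_j-t_{j-1})G}f_j\big)\,d\mu.$$
The right side is the corresponding expectation for the limit process. This proves both parts of the theorem. \qed

\end{document}
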